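\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Logarithmic estimates for oscillatory integral operators]{Logarithmic endpoint estimates for oscillatory integral operators via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\lambda^{\varepsilon}$ loss in the sharp $L^p$ estimates of Guth, Hickman and Iliopoulou for H\"ormander-type operators with positive-definite phase is replaced by a power of $\log\lambda$ in every dimension. In even dimensions some power of $\log\lambda$ is necessary. The phase need only be $C^{1,\gamma}$ in the spatial variable, for an arbitrary $\gamma>0$. The main step is a proof of the $k$-linear H\"ormander conjecture with a logarithmic loss.
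\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $n\ge2$, $d:=n-1$ and $0<\gamma\le1$. A real function $\phi(z;\omega)$ on the product of unit balls $B^n\times B^d$ is said to be \emph{of class $C^{1,\gamma}$} if, for every multi-index $\alpha$, both $\partial_\omega^\alpha\phi$ and $\partial_z\partial^\alpha_\omega\phi$ are bounded and H\"older continuous of order $\gamma$. Fix such a phase and an amplitude $a\in C_c^\infty(B^n\times B^d)$, and assume the following.
\begin{itemize}
\item[H1)] The matrix $\partial_z\partial_\omega\phi$ has rank $d$. Its kernel is then spanned by a unit vector $G(z;\omega)\in\R^n$.
\item[H2$^+$)] With a suitable choice of sign for $G$, the matrix $\partial^2_{\omega\omega}\langle\partial_z\phi(z;\omega),G(z;\omega_0)\rangle|_{\omega=\omega_0}$ is positive-definite for $(z;\omega_0)\in\operatorname{supp}a$.
\end{itemize}
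The associated \emph{H\"ormander-type operator with positive-definite phase} is
\[
T^\lambda f(z):=\int e^{i\lambda\phi(z/\lambda;\omega)}a(z/\lambda;\omega)f(\omega)\ud\omega .
\]
Its critical exponent is
\[
p_n:=2\cdot\frac{3n+1}{3n-3}\quad(n\text{ odd}),\qquad p_n:=2\cdot\frac{3n+2}{3n-2}\quad(n\text{ even}).
\]

\begin{theorem}[Guth--Hickman--Iliopoulou \cite{GHI}]\label{GHI}
If $\phi$ is $C^\infty$ and $p\ge p_n$, then $\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{\varepsilon,\phi,a}\lambda^\varepsilon\|f\|_{L^p(B^d)}$ for every $\varepsilon>0$.
\end{theorem}

The range of $p$ cannot be enlarged, and the loss can be removed when $p>p_n$ \cite[\S2, \S12]{GHI}. This article concerns the size of the loss at $p=p_n$. The main result strengthens the conclusion of Theorem~\ref{GHI} and weakens its hypothesis.

\begin{theorem}\label{main}
There is an exponent $C=C(n,\gamma)$ such that every H\"ormander-type operator with positive-definite phase of class $C^{1,\gamma}$ satisfies
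\[
\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{\phi,a}(\log\lambda)^{C}\|f\|_{L^p(B^d)}\qquad\text{for all $p\ge p_n$ and $\lambda\ge2$.}
\]
\end{theorem}

In even dimensions this is optimal apart from the value of $C$, as is seen by combining two known constructions.

\begin{proposition}\label{lower}
For every even $n$ there is a H\"ormander-type operator with positive-definite polynomial phase for which $\|T^\lambda\|_{L^\infty\to L^{p_n}}\gtrsim(\log\lambda)^{2/(3n+2)}$ for large $\lambda$.
\end{proposition}

The best exponent is not determined here. It is natural to expect that it equals $2/(3n+2)$ for smooth phases in even dimensions, but the proof gives a much larger value. No lower bound is claimed for odd $n$.

\subsection{Historical remarks}

For $n=2$ and smooth phases, H\"ormander \cite{Ho} obtained the sharp factor $(\log\lambda)^{1/4}$. In higher dimensions Theorem~\ref{GHI} followed work of Stein \cite{St}, Bourgain \cite{Bo}, Lee \cite{Lee} and Bourgain--Guth \cite{BG}. It has since been extended to other signatures by Hickman--Iliopoulou \cite{HI}, and to off-diagonal exponents by Gao--Wu--Xi \cite{GWX} and Ballesta-Yag\"ue--Hickman--Roy \cite{BHR}. These extensions concern smooth phases and lose $\lambda^\varepsilon$ at the critical exponent.

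\subsection{Multilinear estimates}

The proof in \cite{GHI} rests on $k$-broad estimates, introduced by Guth \cite{G18} as a substitute for $k$-linear ones. Here the $k$-linear estimates \cite[\S1.4]{GHI} are proved directly, with a logarithmic loss.

\begin{theorem}\label{klinear}
Let $2\le k\le n$, $0<\nu\le1$, and let $T_0^\lambda,\dots,T_{k-1}^\lambda$ have positive-definite phases of class $C^{1,\gamma}$. Suppose that $|\bigwedge_jG_j(z/\lambda;\omega_j)|\ge\nu$ whenever $z\in E\subseteq\R^n$, $\omega_j\in\operatorname{supp}f_j$ and $(z/\lambda;\omega_j)\in\operatorname{supp}a_j$ for all $j$. Then, for $p=2(n+k)/(n+k-2)$ and $\lambda\ge2$,
\[
\Big\|\prod_j|T_j^\lambda f_j|^{1/k}\Big\|_{L^p(E)}\lesssim(\nu^{-1}\log\lambda)^{C(n,\gamma)}\prod_j\|f_j\|_{2}^{1/k}.
\]
The implied constant is uniform over families of operators which satisfy the hypotheses uniformly.
\end{theorem}

With a $\lambda^\varepsilon$ loss and smooth phases, the cases $k=2$ and $k=n$ are due to Lee \cite{Lee} and Bennett--Carbery--Tao \cite{BCT}. For Fourier extension operators and $k<n$, Temur \cite{Te} has very recently proved the estimate without any loss. His argument combines polynomial partitioning with a comparison of local averages of squared waves at successive scales. Such a comparison also underlies \S\ref{densities}, although his theorem is not used.

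\subsection*{Structure of the article}
Proposition~\ref{lower} is proved in \S\ref{necessary}, and the method is outlined in \S\ref{features}. After the reductions of \S\ref{reductions} and the preliminaries of \S\S\ref{entropy}--\ref{densities}, Theorem~\ref{klinear} is proved in \S\ref{proof}. Theorem~\ref{main} is deduced in \S\ref{linear}. Throughout, $z=(x,t)\in\R^d\times\R$, $\jb y:=(1+|y|^2)^{1/2}$, and exponents denoted by $C$ depend only on $n$ and $\gamma$.

\section{Necessary conditions}\label{necessary}

The example is the product of the Kakeya compression example of \cite{BG} and \cite[\S2.3]{GHI} with a planar Besicovitch set, the latter being used as in \cite{BCSS}.

\begin{proof}[Proof (of Proposition~\ref{lower})]
Let $n=2m+2$ and $\phi=x\cdot\omega+\frac12\langle\mathbf A(t)\omega,\omega\rangle$, where $\mathbf A(t)$ is the direct sum of $m$ copies of $\left(\begin{smallmatrix}t&t^2\\t^2&t+t^3\end{smallmatrix}\right)$ and the $1\times1$ block $(t)$. Take $a$ with small support and equal to $1$ near the origin, and let $c>0$ be small. By \cite{Ke} there is a function $\beta\colon[0,c]\to[-c,c]$ such that the $\lambda^{-1/2}$-neighbourhood of the union of the segments $\{(\beta(w)-tw,t):0\le t\le c\}$ has area $O(1/\log\lambda)$.

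For $\bar\omega\in\lambda^{-1/2}\Z^d\cap[0,c]^d$ define $y\in\R^d$ by $y_{2j-1}=-\bar\omega_{2j}$ and $y_{2j}=0$ for $1\le j\le m$, and $y_d=\beta(\bar\omega_d)$. Let $f_{\bar\omega}$ equal $e^{-i\lambda y\cdot\omega}$ on $B(\bar\omega,c\lambda^{-1/2})$ and $0$ elsewhere. Then $|T^\lambda f_{\bar\omega}|\gtrsim\lambda^{-d/2}$ on the $\lambda$-dilate of the $\lambda^{-1/2}$-neighbourhood of the curve $x=y-\mathbf A(t)\bar\omega$, $0\le t\le c$. All these curves satisfy $x_{2j}=tx_{2j-1}$ for $j\le m$. The union $E$ of the tubes therefore has measure $O(\lambda^{(3n+2)/4}/\log\lambda)$.

For some choice of signs, $f=\sum\pm f_{\bar\omega}$ satisfies $\|T^\lambda f\|_{L^2(E)}^2\ge\sum\|T^\lambda f_{\bar\omega}\|^2_{L^2(E)}\gtrsim\lambda$. Since $\|f\|_\infty=1$ and $1/2-1/p_n=2/(3n+2)$, H\"older's inequality gives the result.
\end{proof}

\section{Key features of the analysis}\label{features}

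\begin{enumerate}[1)]
\item \textbf{Entropy.} To obtain a logarithmic bound, one cannot afford a constant factor at every scale. A level set is therefore studied through the entropy of a random point of it, blurred by increasing Gaussian noise. Consecutive scales differ by a power of $\log\lambda$ and the errors are summable. This combines the iteration of the Loomis--Whitney inequality in \cite{G15} with its entropic form \cite{CC}.
\item \textbf{Equidistribution or a new direction.} At each scale, either the wave is essentially constant orthogonally to the directions found so far, or its local spectrum contains a new direction, which can be used at larger scales. The second alternative occurs at most $n-k$ times. The hypothesis H2$^+$) enters through \eqref{normal}, which identifies differences of velocities with differences of frequencies.
\item \textbf{Cancellation in the narrow case.} For even $n$ the narrow case of the Bourgain--Guth argument \cite{BG} gains nothing, so it cannot simply be iterated. It is shown instead that the oscillating part of $|T^\lambda f|^2$ does gain, in the spirit of the high--low method \cite{GMW}. This yields a single self-improving inequality.
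\end{enumerate}

\section{Reductions}\label{reductions}

\subsection{Localising the multilinear estimate}

Put
\[
N:=\log\lambda,\qquad W:=(N/\nu)^A,\qquad J_0:=8d+5,\qquad J:=J_0+30 .
\]
The letter $\eta$ denotes $W^{-c}$ for some $c=c(n)>0$, which may decrease from line to line. The exponent $A=A(n)$ is so large that the bounded powers of $N$ occurring below are absorbed by $\eta$. One may assume that $\lambda$ is large in terms of the phases, so the constants in errors $O(\log W)$ depend only on $n$ and $\gamma$. One may also assume that $W$ is less than a small power of $\lambda$, since otherwise Theorem~\ref{klinear} is trivial. Let $\Lambda$ be the largest integer power of $W$ not exceeding $\lambda W^{-2J/\gamma}$.

Split $E\cap B(0,\lambda)$ into $W^C$ pieces of diameter $\Lambda$, and each $f_j$ into $W^C$ pieces with supports of diameter $W^{-J}$. A combination of pieces which contributes to the integral contains a tuple $(z,\omega_0,\dots,\omega_{k-1})$ at which all the hypotheses hold. Translate this tuple to the origin, and remove the amplitudes by Fourier expansion in $\omega$. The operators become $T_jf=\int e^{i\Phi_j}f\ud\omega$, where $\Phi_j(z;\omega):=\lambda\phi_j(z/\lambda;\omega)$. Normalise $\|f_j\|_2=1$.

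\begin{proposition}\label{level}
Let $X\subseteq B(0,2\Lambda)$ be a non-empty union of unit cubes, on each of which $\sup|T_jf_j|\ge\alpha_j>0$ for all $j$. Suppose $\alpha_0=\max_j\alpha_j$ and put $L_j:=\log\big(\lambda/(\alpha_j^2|X|)\big)$. Then
\[
nN\le\log|X|+\sum_{j=0}^{k-1}L_j+\frac{n-k}2(L_0+N)+O(\log W).
\]
\end{proposition}

\begin{proof}[Proof (of Theorem~\ref{klinear})]
Let $\alpha$ be the geometric mean of the $\alpha_j$. Since $L_0$ is at most the mean of the $L_j$, the proposition gives $\alpha^{n+k}|X|^{(n+k-2)/2}\le W^C$, that is, $\alpha^p|X|\le W^C$. Sort the unit cubes into $O(N^k)$ classes by the dyadic sizes of the $\sup|T_jf_j|$, relabelling the operators for each class. The cubes on which one of these is less than $\lambda^{-kn}$ contribute $O(1)$.
\end{proof}

Choose co-ordinates in which every $G_j(0;0)$ has $t$-component $\gtrsim1$ in modulus. The curves $\partial_\omega\Phi_j(z;\omega)=\mathrm{const}$ then have velocity
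\[
v_j(z;\omega):=-(\partial_x\partial_\omega\Phi_j)^{-1}\partial_t\partial_\omega\Phi_j .
\]
Write $\Phi:=\Phi_0$ and $v:=v_0$. By H2$^+$), the matrix $(\partial_x\partial_\omega\Phi)\partial_\omega v$ is symmetric and definite. After linear changes of $\omega$ and $x$, and possibly reversing $t$, both factors equal $I$ at the origin. Hence on $\mathcal R:=\{|z|\le W^J\Lambda,\ |\omega|\le W^{5-J}\}$,
\begin{equation}\label{normal}
\partial_x\partial_\omega\Phi-I,\quad\partial_\omega v-I,\quad v_j-v_j(0;0)\quad\text{are all }O(W^{5-J}).
\end{equation}
This is the only use of H\"older continuity in the proof of Proposition~\ref{level}. One also has
\begin{equation}\label{mixed}
\big|\partial_\omega\Phi(z';\omega')-\partial_\omega\Phi(z;\omega')-\partial_\omega\Phi(z';\omega)+\partial_\omega\Phi(z;\omega)\big|\lesssim|z-z'||\omega-\omega'|.
\end{equation}
A point $(z;\omega)\in\mathcal R$ will be identified with $(y,t,\omega)$, where $y=\partial_\omega\Phi(z;\omega)$. This change of variables is injective and has Jacobian $1+O(\eta)$. Densities and entropies refer to $\mathrm dy\,\mathrm dt\,\mathrm d\omega$. Each $\Phi_j$ defines similar co-ordinates, with Jacobian $\sim1$.

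\subsection{Model phases and parabolic rescaling}\label{model}

This subsection is used only in \S\ref{linear}. To prove Theorem~\ref{main} it suffices to treat $Tf=\int e^{i\lambda\phi(z/\lambda;\omega)}f\ud\omega$, with $f$ supported in $[0,1]^d$, on slabs $\R^d\times I$ with $|I|=\lambda$, for a globally defined phase
\[
\phi=x\cdot\omega+t|\omega|^2/2+\mathcal E(z;\omega).
\]
Here $\mathcal E$ is compactly supported and of class $C^{1,\gamma}$, and $|\partial_z\partial_\omega^\alpha\mathcal E|\le c_0$ for $|\alpha|\le2$, with $c_0$ a small dimensional constant.

Indeed, localise near a point, taken to be the origin, and remove the amplitude as above. Subtract $\phi(z;0)+\phi(0;\omega)-\phi(0;0)$ and use $x=\partial_\omega\phi(z;0)$ as a co-ordinate. By H2$^+$) a linear change gives $\partial_t\partial^2_{\omega\omega}\phi(0;0)=I$. As $\delta\to0$, the function $\delta^{-3}\phi(\delta^2x,\delta t;\delta\omega)-x\cdot\omega-t|\omega|^2/2$ then tends locally uniformly to $0$, with its derivatives $\partial_\omega^\alpha$ and $\partial_z\partial_\omega^\alpha$. Fix a small $\delta$ and multiply by a cut-off.

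For $0<r\le1$ and $\bar\omega\in\R^d$ define the rescaled phase
\[
\tilde\phi(\tilde x,t;\omega):=r^{-2}\big(\phi(x,t;\bar\omega+r\omega)-\phi(x,t;\bar\omega)\big),\qquad r\tilde x=\partial_\omega\phi(x,t;\bar\omega).
\]
Let $\mathcal P$ consist of $\phi$ and all its rescalings. This family is closed under rescaling. Each $\tilde\phi$ equals $\tilde x\cdot\omega+t|\omega|^2/2+\tilde{\mathcal E}$, where $\tilde{\mathcal E}$ and $\partial_\omega\tilde{\mathcal E}$ vanish at $\omega=0$ and $\partial^2_{\omega\omega}\tilde{\mathcal E}=(\partial^2_{\omega\omega}\mathcal E)(x,t;\bar\omega+r\omega)$. On $\R^n\times[-10,10]^d$ these error terms are therefore uniformly of class $C^{1,\gamma}$, and satisfy the smallness condition with $O(c_0)$.

If $\tilde f(\omega)=f(\bar\omega+r\omega)$, then $|Tf(z)|=r^d|\tilde T\tilde f(\tilde z)|$, where $\tilde T$ has phase $\tilde\phi$ and parameter $r^2\lambda$. The map $z\mapsto\tilde z$ takes slabs to slabs and has Jacobian $\sim r^{d+2}$. Thus an estimate for $\|\tilde T\tilde f\|_p^p/\|\tilde f\|_p^p$ transfers to $T$ with the factor $r^{dp-2n}$. Differences of velocities at a point are multiplied by $r^{-1}(I+O(c_0))$.

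\section{Entropy preliminaries}\label{entropy}

Write $h$ for differential entropy and $I$ for mutual information; see \cite{CT}. If $\xi$ is independent of $Z$, then
\begin{equation}\label{increment}
h(Z+\xi)-h(Z)=I(\xi;Z+\xi)\ge0 .
\end{equation}
By the data processing inequality, this quantity decreases when independent noise is added to $Z$. It increases on average under conditioning on $S$, provided $(Z,S)$ is independent of $\xi$. If $g,g'$ are Gaussian vectors with covariances $0<\Sigma\le\Sigma'$, independent of $(Z,\omega)$, then $I(Z;Z+g'|\omega)\le I(Z;Z+g|\omega)$, and so
\begin{equation}\label{crude}
0\le h(Z+g',\omega)-h(Z+g,\omega)\le\tfrac12\log(\det\Sigma'/\det\Sigma).
\end{equation}
For a positive function $F$ define the normalised relative entropy
\[
\kappa(Y;F):=N-h(Y)-\E\log F(Y).
\]
Suppose that a Markov kernel takes $Y$ to $Y'$, and takes the restriction of $F$ to the support of $Y$ to a density at most $cF'$. Then $\kappa(Y';F')\le\kappa(Y;F)+\log c$, again by data processing.

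Call a random vector \emph{tame} if its density and first moment are at most $\lambda^{O(1)}$. The entropy of a tame vector is $O(N)$.

\begin{lemma}\label{continuity}
If the laws of two tame vectors are within $\delta\ge1/\lambda$ in total variation, then their entropies differ by $O(\delta N)$.
\end{lemma}

\begin{proof}
Assume $\delta\le1/2$ and write the densities as $(1-\delta)\pi_0+\delta\pi_i$ for $i=1,2$, where $\pi_0,\pi_1,\pi_2$ are tame probability densities. The entropy of each mixture is $(1-\delta)h(\pi_0)+\delta h(\pi_i)+O(\delta\log(1/\delta))$.
\end{proof}

From now on every standard Gaussian is conditioned to have modulus at most $N$. This changes its law by $O(e^{-N^2/4})$. By Lemma~\ref{continuity}, entropy relations valid for true Gaussians remain valid up to negligible errors. The truncation ensures that all random points in \S\ref{proof} lie in $\mathcal R$. The vectors whose entropies are taken there are bounded and have densities at most $\lambda^{O(1)}$, so they are tame.

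\begin{lemma}[Approximate data processing]\label{simulation}
Let $Z=(Z_0+g,\omega)$, where $g$ is a Gaussian in $\R^n$ with covariance $\Sigma\ge I$, independent of $(\xi,Z_0,\omega)$. Suppose $Z'=(Z_0',\omega')$ is a function of $Y$ and of auxiliary variables independent of $(\xi,Y)$. Suppose also that, with probability at least $1-\eta$,
\[
\omega'=\omega\quad\text{and}\quad|\Sigma^{-1/2}(Z_0'-Z_0-g)|\le\eta .
\]
If $(\xi,\omega)$ and $(\xi,\omega')$ are tame and $|Z|,|Z'|\le\lambda^{O(1)}$, then $I(\xi;Z)\le I(\xi;Y)+O(\eta^{1/2}N)$.
\end{lemma}

\begin{proof}
Add $\eta^{1/2}g'$ to the first components of $Z$ and $Z'$, where $g'$ is an independent copy of $g$. By \eqref{crude} this changes $I(\xi;Z)$ by $O(\eta)$. The laws of $(\xi,Z)$ and $(\xi,Z')$ are now tame and within $O(\eta^{1/2})$ in total variation. Apply Lemma~\ref{continuity} and the inequality $I(\xi;Z')\le I(\xi;Y)$.
\end{proof}

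\section{Phase space densities and transverse equidistribution}\label{densities}

\subsection{The kernels}

In this section a subscript $\sigma$ or $r$ on a kernel denotes its mass-preserving dilate. Let $\mathfrak g$ be the standard Gaussian density on $\R^d$, and $\chi$ the probability density proportional to $e^{-|\omega|}$. Given a subspace $U\subseteq\R^d$, let $\pi^i$ be the probability measure on $U^\perp$ with density proportional to $\jb{y/W^i}^{-d-1}$. Define
\[
\Gamma^0:=\mathfrak g+W^{-1/4}\jb y^{-d-1},\qquad\mu:=\delta_0+W^{-1/2}\sum_{i=1}^4\pi^i,\qquad\Gamma:=\Gamma^0*\mu .
\]
Then $\Gamma(y)=W^{O(1)}\jb y^{-d-1}$, and
\begin{equation}\label{kernel}
|\nabla\log\Gamma|\lesssim\log W,\qquad\Gamma(y+u)\lesssim W\jb u^{d+1}\Gamma(y),\qquad\Gamma_{1/W}*\mathfrak g\le(1+\eta)\Gamma .
\end{equation}
The first two bounds hold for $\Gamma^0$ and are preserved by convolution. For the third, splitting the convolution at $|u|=W^{-1/2}$ gives $\Gamma^0_{1/W}*\mathfrak g\le(1+\eta)\Gamma^0$. It remains to note that $\mu_{1/W}\le\mu+W^{-1/2}\pi^0$ and $\Gamma^0*\pi^0\lesssim\jb y^{-d-1}\le W^{1/4}\Gamma^0$.

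\subsection{The densities}

Let $(\Phi,f)$ stand for any of the pairs $(\Phi_j,f_j)$, and put $f_z:=e^{i\Phi(z;\cdot)}f$. As in \cite{Tao}, energy is measured by a Gabor transform. Fix a real $\varphi\in C_c^\infty(B^d)$ with $\|\varphi\|_2=1$ and consider the $L^2$-isometry
\[
V_\rho f(y,\xi):=(2\pi\rho)^{-d/2}\int e^{iy\cdot\zeta}f(\zeta)\varphi\big((\zeta-\xi)/\rho\big)\ud\zeta .
\]
For $\sigma\le\lambda$ and $W^2/\sigma\le r\le W^{-10}$ set
\[
\mathcal Q_u(f):=\iint|V_{W/\sigma}f(y,\xi)|^2\,\Gamma_\sigma(y-u)\chi_r(\xi-\omega)\ud y\ud\xi,\qquad F_{\sigma,r}(z;\omega):=\lambda^{-d}+\mathcal Q_0(f_z).
\]
Owing to the term $\lambda^{-d}$, the region $|\xi-\omega|>N^2r$ is always negligible. Changing $U$ multiplies $F_{\sigma,r}$ by $W^{O(1)}$, and $|\nabla_\omega\log F_{\sigma,r}|\le1/r$. Since $\int_{B^d}F_{\sigma,r}\ud\omega\lesssim\sigma^{-d}$, Jensen's inequality shows that every $\mathcal R$-valued $Y$ satisfies
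\begin{equation}\label{terminal}
\kappa(Y;F_{\sigma,r})\ge-O(\log W)\qquad\text{if }\sigma\ge\lambda W^{-C}.
\end{equation}

\begin{lemma}\label{transport}
The following hold on $\mathcal R$.
\begin{enumerate}[i)]
\item If $|z-z'|\le\sigma/(Wr)$ and $u=\partial_\omega\Phi(z';\omega)-\partial_\omega\Phi(z;\omega)$, then
\[
F_{\sigma,r}(z';\omega)=(1+O(\eta))(\lambda^{-d}+\mathcal Q_u(f_z)).
\]
In particular, $F_{\sigma,r}(z';\omega)/F_{\sigma,r}(z;\omega)$ is $1+O(\eta)$ if $u=0$, and $W^{O(1)}$ if $|u|\le W^{O(1)}\sigma$.
\item $F_{\sigma,r}*\mathfrak g_{W\sigma}\le(1+\eta)F_{W\sigma,r}$, where the convolution is in the co-ordinate $y$ and the Gaussian is truncated.
\item If $r\ge W^3/\sigma$, then
\[
F_{\sigma,r}(z;\omega)=(1+O(\eta))\int_{|\omega'-\omega|\le N^2r}F_{\sigma,r/W}(z;\omega')\chi_r(\omega-\omega')\ud\omega'.
\]
\item If $\sigma,|z-z'|\le W^{O(1)}$ and $r\ge W^{1-J}$, then $F_{\sigma,r}(z';\omega)\ge W^{-C}e^{-|\omega|/r}|Tf(z)|^2$.
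\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $\rho=W/\sigma$ and $\psi=\Phi(z';\cdot)-\Phi(z;\cdot)$, cut off away from the support of $f$. All derivatives of $\psi$ are $O(\sigma/(Wr))=O(\rho^{-2})$. The contraction $\mathcal U:=V_\rho e^{i\psi}V_\rho^*$ maps $V_\rho f_z$ to $V_\rho f_{z'}$, and $\mathcal U^*$ does the reverse. Its kernel vanishes unless $|\xi-\xi'|\le2\rho$. By integration by parts it is $O_M(\jb R^{-M})$, where $R:=\rho|y'-y+\nabla\psi(\xi)|$. Put
\[
w'=\Gamma_\sigma(y')\chi_r(\xi'-\omega),\qquad w=\Gamma_\sigma(y-\nabla\psi(\xi))\chi_r(\xi-\omega).
\]
By \eqref{kernel}, on the support of the kernel $(w'/w)^{\pm1}$ is $1+O(\eta)$ if $R\le W^{1/2}$, and is always $O(W\jb R^{d+1})$. Schur's test gives $\|w'^{1/2}\mathcal Uw^{-1/2}-\mathcal U\|\lesssim\eta$, and likewise for $\mathcal U^*$. Hence $\iint|V_\rho f_{z'}|^2w'=(1+O(\eta))\iint|V_\rho f_z|^2w$. Finally, $|\nabla\psi(\xi)-u|\lesssim N^2\sigma/W$ for $|\xi-\omega|\le N^2r$, so $\nabla\psi(\xi)$ may be replaced by $u$.

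ii) By i) and \eqref{kernel}, it remains to change the window from $W/\sigma$ to $1/\sigma$ in an integral with weight $\Gamma_{W\sigma}\chi_r$. This is done in $O(\log W)$ steps of ratio at most $2$, applying the preceding argument to $V_{\rho'}V_\rho^*$.

iii) This follows from $\chi_{r/W}*\chi_r=(1+O(\eta))\chi_r$.

iv) Write $Tf(z)=\langle f_{z'},b\rangle=\langle V_\rho f_{z'},V_\rho b\rangle$, where $b$ is supported in $B(0,r)$ and $|\partial^\alpha b|\lesssim W^{C|\alpha|}$. Then apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Transverse equidistribution}

For an integer $a\ge J$ let $\sigma_a:=W^a$, $r_a:=W^{2-a}$ and $F_a:=F_{\sigma_a,r_a}$. Let $M_0=M_0(n)$ be large.

\begin{definition}
Given $a$, $U$ and $(z;\omega)$, a frequency $\omega'\in B(\omega,2N^2r_a)$ is \emph{heavy} if $F_{a+J}(z;\omega')\ge W^{-M_0}F_a(z;\omega)$. The point $(z;\omega)$ is \emph{flat} if the projection of the heavy frequencies to $U^\perp$ has diameter at most $W^{-a-4}$.
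\end{definition}

\begin{lemma}\label{flat}
If $(y,t,\omega)$ is flat, $|u|,|u'|\le W^2\sigma_a$ and $u-u'\in U^\perp$, then
\[
F_a(y+u,t,\omega)=(1+O(\eta))F_a(y+u',t,\omega).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\sigma_a$, $V=V_{W/\sigma_{a+J}}$, and let $\mathcal H$ be the set of heavy frequencies. Write $f_z=f'+f''$ with $f':=V^*(1_{\mathcal H}(\xi)Vf_z)$. Schur's test for $V_{W/\sigma}V^*$ gives
\[
\mathcal Q_u(f'')\le W^C\iint_{\xi\notin\mathcal H}|Vf_z|^2\,\Gamma_{\sigma_{a+J}}(y)\chi_{r_a}(\xi-\omega)\ud y\ud\xi .
\]
Cover $B(\omega,2N^2r_a)\setminus\mathcal H$ by $W^C$ balls of radius $r_{a+J}$ centred in that set. It follows that $\mathcal Q_u(f'')\le W^{C-M_0}F_a(z;\omega)$, with $C$ independent of $M_0$. For large $M_0$, Lemma~\ref{transport} i) yields $F_a(y+u,t,\omega)=(1+O(\eta))(\lambda^{-d}+\mathcal Q_u(f'))$.

As a function of $u$, $\mathcal Q_u(f')=P*\mu_\sigma$, where $P\ge0$ is the same expression formed with $\Gamma^0$. By flatness, the support of $f'$ projects to a subset of $U^\perp$ of diameter $O(W^{-a-4})$. The spectrum of $P$ therefore lies within $O(W^{-a-4})$ of $U$, and so $|\nabla_{U^\perp}P|\lesssim W^{-a-4}P*\pi^4_\sigma$. Since $\pi^4*\mu\lesssim\pi^4\le W^{1/2}\mu$, one obtains $|\nabla_{U^\perp}\mathcal Q_u(f')|\lesssim W^{-a-7/2}\mathcal Q_u(f')$. Integrate this from $u$ to $u'$.
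\end{proof}

\section{Proof of the $k$-linear estimate}\label{proof}

In this section Proposition~\ref{level} is proved. Unless otherwise indicated, densities and co-ordinates are those of $(\Phi,f_0)$.

\subsection{A random sequence in phase space}

A \emph{level} is a pair $(b_i,\Delta_i)\in\Z\times\R^d$. The levels will satisfy $b_1\le b_2\le\cdots$ and, with $e_i:=W^{b_i}\Delta_i$,
\begin{equation}\label{frame}
|e_i|\le W^3,\qquad\operatorname{dist}\big(e_i,\operatorname{span}(e_1,\dots,e_{i-1})\big)\ge W^{-5}.
\end{equation}
Attach to each level the scales
\[
\varrho_i:=W^{4-J-b_i},\qquad\ell_{i,a}:=\min(W^{a+b_i+J_0+3},\Lambda),\qquad\text{so that }\varrho_i\ell_{i,a}\le W^{-23}\sigma_a .
\]
Random points $Y_a=(z_a;\omega_a)$ are now defined for $J\le a\le\bar a:=\log_W\Lambda$. At stage $a$ the levels $1,\dots,j(a)$ are \emph{active}. Put $U_a:=\operatorname{span}(e_1,\dots,e_{j(a)})$ and $\ell_a:=\ell_{j(a),a}$. The density $F_a$ and flatness at stage $a$ refer to $U=U_a$.

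The levels $b_i=0$, $\Delta_i=v_i(0;0)-v(0;0)$, $1\le i\le k-1$, are active from the start. They satisfy \eqref{frame} by transversality. Let $z_*=(x_*,t_*)$ be uniform in $X$, let $\omega_{J-1}=\omega_J$ be uniform in $B(0,r_J)$, and let $g_a\in\R^d$ and $\theta_a\in\R$ be standard Gaussians, all independent. Obtain $Y_J$ from $(z_*;\omega_J)$ by adding $\sigma_Jg_J$ to $y$ and $\ell_J\theta_J$ to $t$. Pass from $Y_a$ to $Y_{a+1}$ by three moves.
\begin{enumerate}[(A)]
\item Add $\sigma_{a+1}g_{a+1}$ to $y$. Call the result $Y_a'$.
\item If $\ell_{a+1}>\ell_a$, add $\ell_{a+1}\theta_{a+1}$ to $t$, keeping $y$ and $\omega$ fixed. Call the result $Y_a''=(z_{a+1};\omega_a)$.
\item Keeping $z_{a+1}$ fixed, choose $\omega_{a+1}\in B(\omega_a,N^2r_a)$ with density proportional to $F_{\sigma_{a+1},r_{a+1}}(z_{a+1};\cdot)\chi_{r_a}(\omega_a-\cdot)$, where $U=U_a$.
\end{enumerate}

New levels are created as follows. Let $a_*$ be the largest integer with $2a_*+3J\le\bar a$. Suppose that $b\le a_*$, that $Y_b$ is not flat, and that no level is waiting to become active. Then a level with $b_i:=b$ is created. Two of the heavy frequencies of $Y_b$ have projections to $U_b^\perp$ more than $W^{-b-4}$ apart. Once $\omega_{b+J}$ is known, one may therefore choose, by a fixed rule, $\Delta_i\in W^{-b-J}\Z^d$ satisfying \eqref{frame} such that
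\begin{equation}\label{heavy}
\omega_{b+J}+\Delta_i\ \text{ is within $O(W^{-b-J})$ of a heavy frequency of $Y_b$.}
\end{equation}
This level is active from stage $b+J+2$ onwards. There are at most $d$ levels.

Let $S_a$ be the list of levels active at stage $a+1$, and $S$ the final list. Then $S_J$ is deterministic, $S_a$ is determined by $Y_J,\dots,Y_{a-1}$, and $S_a$ determines $S_{a-1}$. The list $S$ takes at most $W^C$ values. Call the step $a\to a+1$ \emph{exceptional} if $U_{a+1}\ne U_a$, or if $a\le a_*$ and $Y_a$ is not flat. Every realisation has $O(1)$ exceptional steps.

Write $\omega_*:=\omega_{\bar a}$. If level $i$ is active at stage $a+1$, then
\begin{equation}\label{drift}
|\omega_*-\omega_c|\le\eta\varrho_i\qquad\text{for all }c\ge a-1.
\end{equation}

In the next two subsections entropies at the step $a\to a+1$ are computed conditionally on a value of $S_a$. Let $\epsilon_a$ be the conditional probability that the step is exceptional, and let $g^\perp_{a+1}$ be the projection of $g_{a+1}$ to $U_a^\perp$. Put
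\[
I_a^t:=I(\theta_{a+1};Y_a''),\qquad I_a^\perp:=\begin{cases}I(g_{a+1}^\perp;Y_a')&a\le a_*,\\0&a>a_*.\end{cases}
\]

\subsection{Decay of the relative entropy}

\begin{lemma}\label{budget}
One has $\kappa(Y_J;F_J)\le L_0+O(\log W)$ and
\begin{equation}\label{decay}
\kappa(Y_{a+1};F_{a+1})\le\kappa(Y_a;F_a)-I_a^\perp-I_a^t+O(\eta+\epsilon_a\log W).
\end{equation}
Moreover, conditionally on $S=\mathbf s$, for every $a$,
\begin{equation}\label{domination}
\kappa(Y_a;F_a)\le L_0+\log\big(1/\PP(S=\mathbf s)\big)+O(\log W).
\end{equation}
\end{lemma}

\begin{proof}
Let $F':=F_{\sigma_{a+1},r_a}$. By parts ii), i) and iii) of Lemma~\ref{transport} respectively, moves (A), (B) and (C) take $F_a$, $F'$ and $F'$ to densities at most $1+\eta$ times $F'$, $F'$ and $F_{a+1}$. There is an extra factor $W^C$ on the at most $d$ occasions when $U$ changes.

The density of $Y_J$ is at most $W^C/|X|$, and $F_J(Y_J)\ge W^{-C}\alpha_0^2$ by part iv). So this density is at most $W^Ce^{L_0-N}F_J$, which is the first claim. The law of $Y_a$ restricted to $\{S=\mathbf s\}$ is dominated by the law obtained by running the moves with the deterministic parameters given by $\mathbf s$. Its density is thus at most $W^Ce^{L_0-N}F_a$, and \eqref{domination} follows.

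For \eqref{decay}, note that no move increases $\kappa$ by more than $\eta$, and a change of $U$ costs $O(\log W)$. Move (B) raises the entropy by $I^t_a$ and changes $\log F'$ by $O(\eta)$.

For $a\le a_*$, perform (A) by first adding the component of the noise in $U_a$. This takes $Y_a$ to some $\tilde Y$ and $F_a$ to its convolution $\tilde F$ with that component, and $\kappa(\tilde Y;\tilde F)\le\kappa(Y_a;F_a)$. Adding the other component raises the entropy by $I_a^\perp$. If $Y_a$ is flat, Lemma~\ref{flat} and Lemma~\ref{transport} ii) give
\[
\tilde F(\tilde Y)\le(1+\eta)F_a*\mathfrak g_{\sigma_{a+1}}(Y_a')\le(1+O(\eta))F'(Y_a').
\]
In any case $\tilde F(\tilde Y)\le W^CF'(Y'_a)$ by parts i) and ii). This proves \eqref{decay}.
\end{proof}

Averaging \eqref{domination} for $a=\bar a$ and using \eqref{terminal} shows that $L_0\ge-O(\log W)$.

\subsection{An almost monotone functional}

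With new independent standard Gaussians $g,g',\theta$, define
\begin{equation}\label{H}
H(\Sigma,\varrho,\ell):=h\big(\partial_\omega\Phi(z_*;\tilde\omega)+\Sigma^{1/2}g,\ t_*+\ell\theta,\ \tilde\omega\big),\qquad\tilde\omega:=\omega_*+\varrho g'.
\end{equation}
Let $j=j(a)$, let $\Pi$ be the projection to $U_a^\perp$, and put
\[
\Sigma_a:=\sigma_a^2\Big(W^{2J_0}\sum_{i\le j}e_ie_i^\top+\Pi\Big).
\]
By \eqref{frame}, the eigenvalues of $\Sigma_a^{1/2}$ on $U_a$ lie between $W^4\sigma_a$ and $O(W^{J_0+3}\sigma_a)$. Define
\[
\Psi_a:=H(\Sigma_a,\varrho_1,\ell_{1,a})+\sum_{l=2}^{j}\big[H(\Sigma_a,\varrho_l,\ell_{l,a})-H(\Sigma_a,\varrho_l,\ell_{l-1,a})\big].
\]
Let $\Sigma_a^{(i)}$ be obtained from $\Sigma_a$ by multiplying the terms containing $e_1,\dots,e_i$ by $W^2$, and set
\[
\delta_{i,a}:=H(\Sigma_a^{(i)},\varrho_i,\ell_{i,a})-H(\Sigma_a^{(i-1)},\varrho_i,\ell_{i,a}).
\]
By \eqref{crude}, $0\le\delta_{i,a}\le\log W$.

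\begin{lemma}\label{step}
With both functionals computed conditionally on $S_a$,
\[
\Psi_{a+1}-\Psi_a\le\sum_{i\le j}\delta_{i,a}+I_a^\perp+I_a^t+1_{a>a_*}(d-j)\log W+O(\eta+\epsilon_a\log W).
\]
\end{lemma}

\begin{proof}
Each increment of $H$ in $\Sigma$ or $\ell$ has the form \eqref{increment} for a Gaussian $\xi$, and increases with the covariance of $\xi$.

\emph{Step 1: refining the frequency.} Let $l<j$, and consider an increment within the ranges $\Sigma_a\le\Sigma\le W^2\Sigma_a$ and $\ell_{l,a}\le\ell\le\ell_{l,a+1}$. It is claimed that its value for $\varrho_l$ is at most its value for $\varrho_{l+1}$, plus $O(\eta)$.

The vector in \eqref{H} for $\varrho_{l+1}$, with $\xi$ added, is the co-ordinate vector of a point $(z';\tilde\omega')$. Add to $\tilde\omega'$ a Gaussian of variance $\varrho_l^2-\varrho_{l+1}^2$, keeping $z'$ fixed. By \eqref{mixed}, the co-ordinates of the new point differ from the corresponding vector for $\varrho_l$ only in $y$, and by $O(N\varrho_l|z'-z_*|)\le\eta\sigma_a$. Lemma~\ref{simulation} gives the claim.

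\emph{Step 2: comparison with the sequence $Y_a$.} It is claimed that
\begin{align}
H(W^2\Sigma_a,\varrho_j,\ell_a)-H(\Sigma_a^{(j)},\varrho_j,\ell_a)&\le I_a^\perp+O(\eta)\quad\text{if }a\le a_*,\label{compare1}\\
H(\Sigma_{a+1},\varrho_{j(a+1)},\ell_{a+1})-H(\Sigma_{a+1},\varrho_{j(a+1)},\ell_a)&\le I_a^t+O(\eta).\label{compare2}
\end{align}
One may assume $\ell_{a+1}>\ell_a$, since this is automatic in \eqref{compare1} and \eqref{compare2} is otherwise trivial. Then $\ell_c\ge W\ell_{c-1}$ for all $c\le a+1$.

Let $\varrho$ denote the frequency scale in either inequality. By \eqref{drift} and Lemma~\ref{continuity}, one may take $\tilde\omega=\omega_{a-1}+\varrho g'$ in \eqref{H}. The variables $g_a,\theta_a,g_{a+1},\theta_{a+1}$ are independent of $(z_*,\omega_{a-1},S_a)$, and so may serve as the noise in \eqref{H}. By \eqref{drift} there is also a standard Gaussian $g''$, independent of the sequence and coupled with $g'$, such that $\tilde\omega':=\omega_a+\varrho g''$ equals $\tilde\omega$ with probability $1-O(\eta)$.

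Apply \eqref{mixed} to each move made so far. Move (A) leading to stage $c$ changes $\partial_\omega\Phi(z;\tilde\omega)$ by $\sigma_cg_c+O(N^2\varrho_1\sigma_c)$. Move (B) changes it by $O(N^2\varrho_{j(c)}\ell_c)$. Both errors are at most $W^{-20}\sigma_c$. Hence the spatial point $z'$ of $Y'_a$ satisfies
\[
\partial_\omega\Phi(z';\tilde\omega)=\partial_\omega\Phi(z_*;\tilde\omega)+\sigma_ag_a+\sigma_{a+1}g_{a+1}+O(\eta\sigma_a),\qquad t'=t_*+\ell_a\theta_a+O(\eta\ell_a).
\]
From $Y_a'$ form the vector $(\partial_\omega\Phi(z';\tilde\omega'),t',\tilde\omega')$, and add a Gaussian in $U_a$ which brings the total covariance on $U_a$ up to that of $\Sigma_a^{(j)}$. Lemma~\ref{simulation} with $\xi=\sigma_{a+1}g_{a+1}^\perp$ gives \eqref{compare1}.

For \eqref{compare2} use $Y_a''$ in the same way. Its time co-ordinate contains the further term $\xi=\ell_{a+1}\theta_{a+1}$. Now add a Gaussian of covariance $\Sigma_{a+1}-\sigma_{a+1}^2I$, and regard $\sigma_ag_a$ as an error.

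\emph{Step 3: changing the parameters.} Suppose first that $U_{a+1}=U_a$. Suppressing $\Sigma$ and $a$, for each $i\le j$ one can write
\[
\Psi=H(\varrho_i,\ell_i)+\sum_{l<i}\big[H(\varrho_l,\ell_l)-H(\varrho_{l+1},\ell_l)\big]+\sum_{l>i}\big[H(\varrho_l,\ell_l)-H(\varrho_l,\ell_{l-1})\big].
\]
When $\Sigma$ increases, the first sum grows by at most $O(\eta)$, by Step 1. The second does not grow, by the remark after \eqref{increment}. Passing from $\Sigma_a^{(i-1)}$ to $\Sigma_a^{(i)}$ therefore costs at most $\delta_{i,a}+O(\eta)$.

Now take $i=j$. The cost of passing from $\Sigma_a^{(j)}$ to $\Sigma_{a+1}=W^2\Sigma_a$ is bounded using \eqref{compare1} if $a\le a_*$, and using \eqref{crude} otherwise. Finally increase the time scales. For $l<j$ this costs at most $O(\eta)$ by Step 1, and for $l=j$ one applies \eqref{compare2}.

If a new level becomes active, the old terms of $\Psi$ change by $O(\log W)$, by \eqref{crude}. The new term is at most the left side of \eqref{compare2}, because $\ell_{j,a+1}\ge\ell_a$.
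\end{proof}

\subsection{The contribution of one level}

In this subsection all quantities, including $\delta_{i,a}$, are computed conditionally on $S=\mathbf s$. For $i\ge k$ put $L_i:=L_0+\log(1/\PP(S=\mathbf s))$.

\begin{lemma}\label{companion}
For every level $i$,
\[
\sum_{b_i+J+2\le a\le\bar a-b_i-J_0-3}\delta_{i,a}\le L_i+\log\big(1/\PP(S=\mathbf s)\big)+O(\log W).
\]
\end{lemma}

\begin{proof}
Write $b=b_i$. For $i\ge k$ put $\Phi_i(z;\omega):=\Phi(z;\omega+\Delta_i)$ and $f_i:=f_0(\cdot+\Delta_i)$. For every $i$, \eqref{normal} shows that along the curves $\partial_\omega\Phi_i(z;\omega)=\mathrm{const}$,
\begin{equation}\label{slope}
\frac{\mathrm d}{\mathrm dt}\partial_\omega\Phi(z;\omega)=\partial_x\partial_\omega\Phi\,(v_i-v)=\Delta_i+O(W^{8-J-b}).
\end{equation}
Let $\ell_c':=W^{c+b+J_0}$ if this is at most $\Lambda$, and $\ell_c':=0$ otherwise. With $\tilde\omega=\omega_*+\varrho_ig'$ and new Gaussians $g_c',\theta_c'$, define, in the co-ordinates of $\Phi_i$,
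\[
P_a:=\Big(\partial_\omega\Phi_i(z_*;\tilde\omega)+\sum_{c=b+J+2}^a\sigma_{c-2}g_c',\ \ t_*+\sum_{c=b+J+2}^a\ell_c'\theta_c',\ \ \tilde\omega\Big).
\]
Let $F^i$ denote the densities of $(\Phi_i,f_i)$ with $U=\R^d$, and put $\kappa_a:=\kappa(P_a;F^i_{\sigma_{a-2},\varrho_i})$. Let $P_a'$ be $P_a$ with the next time increment added, and put $I_a:=I(\theta'_{a+1};P_a')$. Parts i) and ii) of Lemma~\ref{transport} give $\kappa_{a+1}\le\kappa_a-I_a+O(\eta)$. By \eqref{terminal},
\[
\sum_aI_a\le\kappa_{b+J+2}+O(\log W).
\]

For $a$ in the stated range, \eqref{slope} shows that the spatial point $z'$ of $P_a'$ satisfies $|t'-t_*|\le\eta\ell_{i,a}$ and
\[
\partial_\omega\Phi(z';\tilde\omega)=\partial_\omega\Phi(z_*;\tilde\omega)+W^{J_0}\sigma_a\big(\theta_a'+W\theta_{a+1}'+O(\eta)\big)e_i+O(\eta\sigma_a).
\]
To $(\partial_\omega\Phi(z';\tilde\omega),t',\tilde\omega)$ add independent Gaussians supplying the remaining terms of $\Sigma_a^{(i-1)}$ and the time noise $\ell_{i,a}\theta$. Lemma~\ref{simulation} then gives $\delta_{i,a}\le I_a+O(\eta)$.

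It remains to bound $\kappa_{b+J+2}$. Write $P=P_{b+J+2}$ and $F^i=F^i_{\sigma_{b+J},\varrho_i}$. Suppose $i<k$. The conditional density of $z_*$ is at most $1/(|X|\PP(S=\mathbf s))$, so $h(P)\ge\log(|X|\PP(S=\mathbf s))-O(\log W)$. Also $\E\log F^i(P)\ge2\log\alpha_i-O(\log W)$ by Lemma~\ref{transport} iv). This is the required bound.

Suppose $i\ge k$, and let $z'$ now be the spatial point of $P$. By \eqref{slope} and the description of the moves in Step 2 above,
\begin{equation}\label{box}
|\omega_b-\tilde\omega|\le W^{C-b},\quad|z_b-z'|\le W^{2b+J+J_0+3},\quad|\partial_\omega\Phi(z_b;\tilde\omega)-\partial_\omega\Phi(z';\tilde\omega)|\le W^{C+b}.
\end{equation}
Thus $P$ confines $Y_b$ to a set of measure $W^{2b+C}$. On the other hand, the new Gaussians in $P$ give $h(P|Y_b)\ge(2b-C)\log W$. Consequently
\[
h(P)=h(Y_b)+h(P|Y_b)-h(Y_b|P)\ge h(Y_b)-O(\log W).
\]
Let $\omega'$ be the heavy frequency in \eqref{heavy}, so that $|\tilde\omega+\Delta_i-\omega'|\le\varrho_i(1+|g'|)$. By Lemma~\ref{transport} i), \eqref{box} and \eqref{mixed}, and since $\varrho_i=W^2r_{b+J}$,
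\[
e^{|g'|}F^i(P)\ge W^{-C}F_{\sigma_{b+J},\varrho_i}(z_b;\omega')\ge W^{-C'}F_{b+J}(z_b;\omega')\ge W^{-C'-M_0}F_b(Y_b).
\]
Hence $\kappa_{b+J+2}\le\kappa(Y_b;F_b)+O(\log W)$, and \eqref{domination} completes the proof.
\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof (of Proposition~\ref{level})]
Add \eqref{decay} to the inequality of Lemma~\ref{step}, so that $I_a^\perp$ and $I_a^t$ cancel. Average over $S_a$ and sum in $a$. Replacing the conditioning on $S_a$ by that on $S_{a+1}$ changes each of the $O(1)$ averaged entropies by at most the Shannon entropy of $S_{a+1}$ given $S_a$. These changes total $O(\log W)$. Also $\E\sum_a\epsilon_a=O(1)$.

At stage $J$ all active levels have the same scales, and the vector in \eqref{H} lies in a set of measure $W^C|X|$. Thus $\Psi_J\le\log|X|+O(\log W)$. At stage $\bar a$ the brackets defining $\Psi$ are non-negative, and its first term is at least $nN-O(\log W)$ owing to the noise alone. With \eqref{terminal}, and writing $\bar\jmath=j(\bar a)$, one obtains
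\begin{equation}\label{total}
nN\le\log|X|+L_0+\E\Big[\sum_{i\le\bar\jmath}\sum_a\delta_{i,a}+(d-\bar\jmath)\frac N2\Big]+O(\log W).
\end{equation}
The inner sum is over the stages at which level $i$ is active. By the remark after \eqref{increment}, \eqref{total} remains true if $\delta_{i,a}$ is computed conditionally on $S$.

Since $\E\log(1/\PP(S=\mathbf s))=O(\log W)$, these terms may be suppressed when Lemma~\ref{companion} is applied. The stages not covered by that lemma contribute at most $(b_i+O(1))\log W$. A level $i<k$ therefore contributes $L_i+O(\log W)$. For $i\ge k$, the sum in the lemma is also at most $N-2b_i\log W$, because $\delta_{i,a}\le\log W$. Taking the mean of the two bounds, this level contributes at most
\[
\tfrac12L_0+\tfrac12(N-2b_i\log W)+b_i\log W+O(\log W)=\tfrac12(L_0+N)+O(\log W).
\]
Finally, $(\bar\jmath-k+1)+(d-\bar\jmath)=n-k$ and $L_0\ge-O(\log W)$. The proposition follows.
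\end{proof}

\section{Going from $k$-linear to linear estimates}\label{linear}

By interpolation with $L^\infty$ it suffices to take $p=p_n$. Put
\[
k:=\lfloor n/2\rfloor+1,\qquad m:=k-2,\qquad s:=\frac2{n+k-2},\qquad q:=1+s .
\]
Then $p=2q$ is the exponent of Theorem~\ref{klinear}, and $dp-2n=(n-k)s\ge ms$.

Work with the family $\mathcal P$ of \S\ref{model}. Fix a large $\lambda_0$, redefine $N:=\log\lambda_0$, and let $1\le\lambda\le\lambda_0$. Norms of functions of $z$ are suprema over slabs of thickness $\lambda$. Let $D$ be the least constant such that $\|Tf\|_p^p\le D\|f\|_p^p$ for all such phases and $\lambda$, and all $f$ supported in $[0,1]^d$. The aim is to show that $D\lesssim N^C$.

Write $f_\tau:=1_\tau f$, and let $v_\tau(z)$ be the velocity at the centre $\omega_\tau$ of a cube $\tau$. By parabolic rescaling,
\begin{equation}\label{rescale}
\|Tf_\tau\|_p^p\lesssim r^{ms}D\|f_\tau\|_p^p\qquad\text{if $\tau$ has side }r\ge\lambda^{-1/2}.
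\end{equation}

Estimates on cubes of side $\lambda$ extend to slabs in the usual way. Absorbing a factor $e^{it_0|\omega|^2/2}$ in $f$, assume $|t|\le\lambda$. Let $f$ be supported in a cube of side at least $\lambda^{-1/2}$, and let $\psi$ be a bump equal to $1$ on it. Write $f=\psi\sum_Bf^B$, where $B$ runs over cubes of side $\lambda$ and $f^B$ is the part of $f$ composed of the characters $e^{-iy\cdot\omega}$, $y\in B$. Integration by parts gives
\begin{equation}\label{tails}
|T(\psi f^B)(z)|\lesssim_M\operatorname{dist}(x,B)^{-M}\|f^B\|_2\qquad\text{if }\operatorname{dist}(x,B)\gg\lambda .
\end{equation}
In particular one has the trivial bound $\|Tf\|_p\lesssim\lambda^C\|f\|_2$, and $D<\infty$.

\subsection{The broad terms}

Let $\tau$ be a dyadic cube of side $R\le1$, and consider the dyadic cubes $\tau'\subseteq3\tau$ of side $\delta R\ge\lambda^{-1/2}$. Call $k$ of them \emph{transverse at $z$} if the matrix with columns $v_{\tau'_i}(z)-v_{\tau'_1}(z)$, $2\le i\le k$, has least singular value at least $C_1\delta R$, with $C_1$ a large constant. Given numbers $w(\tau')\ge0$, let $\Br_\tau$ be the maximum of $\min_iw(\tau_i')$ over transverse tuples, or $0$ if there are none.

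\begin{lemma}\label{broad}
\begin{enumerate}[i)]
\item The velocities $v_{\tau'}(z)$ with $w(\tau')>\Br_\tau$ lie within $O(\delta R)$ of an affine $m$-plane.
\item Suppose $w(\tau')\lesssim\int|Tf_{\tau',y}(z)|^2\ud\pi(y)$ for a measure $\pi$, where $f_{\tau',y}$ is supported in $3\tau'$ and $\int\|f_{\tau',y}\|_2^2\ud\pi(y)\lesssim\|f_{3\tau'}\|_2^2$. Then
\[
\|\Br_\tau\|_q^q\lesssim(N/\delta)^CR^{ms}\|f_{5\tau}\|_p^p .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
i) Choose one of these velocities, and then $m+1$ more, each as far as possible from the affine span of its predecessors. The least singular value of the resulting matrix is at least a constant times the last distance, which is therefore $O(\delta R)$.

ii) By parabolic rescaling assume $R=1$. There are $\delta^{-C}$ tuples. On the set where a given tuple is transverse, Theorem~\ref{klinear} applies with $\nu\sim\delta^{k-1}$ to functions supported in the cubes $5\tau_i'$. By \eqref{tails} and $p\ge2$, the estimate extends to slabs. It extends to square functions by randomising each factor with independent Gaussians, since $p/k\le2$. Conclude by H\"older's inequality in $\omega$.
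\end{proof}

The next lemma runs the Bourgain--Guth dichotomy through all scales at once. It uses the fact that a set which is very flat at every scale is small; compare \cite{MV}.

\begin{lemma}\label{pruning}
Fix $z$ and a dyadic $\delta\sim N^{-2}$. Let $w\ge0$ be defined on the dyadic subcubes of $[0,1]^d$ of side $r\ge\lambda^{-1/2}$, and extended additively. Then
\[
\Big(\sum_{\tau:\,r}w(\tau)\Big)^q\lesssim N^C\Big(r^{-ms}\sum_{\tau:\,r}w(\tau)^q+\sum_{r/\delta\le R\le1}R^{-ms}\sum_{\tau:\,R}\Br_\tau^q\Big),
\]
where $R$ is dyadic and $\tau:R$ indicates cubes of side $R$.
\end{lemma}

\begin{proof}
Delete $r$-cubes in rounds $R=1,1/2,\dots,r/\delta$. In round $R$, for each $R$-cube $\tau$ containing a survivor of the earlier rounds, delete the contents of all $\tau'\subseteq3\tau$ with $w(\tau')\le\Br_\tau$. This removes weight $O(\delta^{-d}\Br_\tau)$. By H\"older's inequality it suffices to show that the survivors of the rounds before round $R$ meet $O(N^CR^{-m})$ cubes of side $R$.

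The map $\omega\mapsto v(z;\omega)$ is bi-Lipschitz. Let $\mathcal V$ be an $R$-separated set of velocities of such survivors, and put $\Theta(R'):=\sup_y\#(\mathcal V\cap B(y,R'))/R'^m$. For $R\le R'\le c$, Lemma~\ref{broad} i) places $\mathcal V\cap B(y,R')$ within $O(\delta R')$ of an $m$-plane. Integrate $\#(\mathcal V\cap B(y',\delta^{1/2}R'))$ over the points $y'$ of this plane in $B(y,(1+\delta^{1/2})R')$. Each point of $\mathcal V\cap B(y,R')$ is counted on a disc of radius $(1-O(\delta))\delta^{1/2}R'$. Hence
\[
\Theta(R')\le(1+O(1/N))\,\Theta(\delta^{1/2}R').
\]
After $O(N)$ iterations the radius lies in $[\delta^{1/2}R,R]$, and so $\#\mathcal V\lesssim N^CR^{-m}$.
\end{proof}

\subsection{Weighted decoupling}

Let $s_1:=2/d>s$ and $p_1:=2+2s_1$. The Bourgain--Demeter theorem \cite{BD} states the following. Suppose the functions $u_\tau$ have spectra in boundedly overlapping $O(r)$-caps of the $O(r^2)$-neighbourhood of a compact positively curved hypersurface in $\R^n$. Then $\|\sum u_\tau\|_{L^{p_1}(\R^n)}\lesssim_\varepsilon r^{-\varepsilon}(\sum\|u_\tau\|_{L^{p_1}(\R^n)}^2)^{1/2}$. The constant is uniform for the surfaces $\Xi(\omega)=\partial_z\phi(\bar z;\omega)$, $\phi\in\mathcal P$.

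A functional form of the refined decoupling inequality of \cite{GIOW} is needed. Let $K$ be a large power of $2$, and let $\theta$ denote dyadic cubes of side $1/K$. Call $G_\theta>0$ \emph{tempered} if
\[
G_\theta(z+z')\lesssim\big(1+|x'-t'v_\theta|/K+|t'|/K^2\big)^CG_\theta(z),
\]
where $(v_\theta,1)$ is normal to $\Xi$ at $\omega_\theta$.

\begin{lemma}\label{decoupling}
If $u_\theta$ has spectrum within $O(K^{-2})$ of $\Xi(\theta)$ and $G_\theta$ is tempered, then
\[
\int\Big|\sum_\theta u_\theta\Big|^{p_1}\Big(\sum_\theta G_\theta\Big)^{-s_1}\lesssim_\varepsilon K^\varepsilon\sum_\theta\int|u_\theta|^{p_1}G_\theta^{-s_1}.
\]
\end{lemma}

\begin{proof}
For $\tau$ of side $r$ let $u_\tau$ and $G_\tau$ be the sums over $\theta\subseteq\tau$. Let $\tau'\subseteq\tau$ have side $r'\sim(r/K)^{1/2}$. Tile $\R^n$ by tubes of width $K$ and length $K/r$ in the direction $(v_\tau,1)$. Multiplication by a band-limited bump $\psi$ adapted to one tube keeps the spectra within $O(r'^2)$ of $\Xi$. Decouple, and apply H\"older's inequality in the form
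\[
\Big(\sum_{\tau'}\|\psi u_{\tau'}\|_{L^{p_1}}^2\Big)^{p_1/2}\le G_\tau^{s_1}\sum_{\tau'}\|\psi u_{\tau'}\|_{L^{p_1}}^{p_1}G_{\tau'}^{-s_1},
\]
with the weights evaluated at the centre of the tube. The weights are essentially constant on the tube and vary polynomially away from it. Summing over the tubes gives
\[
\int|u_\tau|^{p_1}G_\tau^{-s_1}\lesssim_{\varepsilon'}K^{\varepsilon'}\sum_{\tau'}\int|u_{\tau'}|^{p_1}G_{\tau'}^{-s_1}.
\]
After $l$ such steps $rK\lesssim K^{2^{-l}}$, and the triangle inequality finishes the proof at a cost $(rK)^C$. Choose $l$ large and then $\varepsilon'$ small.
\end{proof}

\subsection{The narrow terms}

Define
\[
e_\theta(z):=\int_{\R^d}|T(e^{iKy\cdot\omega}f_\theta)(z)|^2\jb y^{-2n}\ud y .
\]
Let $C_2$ be large compared with $C_1$, and put $\mu:=p/p_1\in(0,1)$.

\begin{lemma}\label{narrow}
Let $\|f\|_p=1$. For any collection of pairs with $C_2\le K|\omega_\theta-\omega_{\theta'}|\le3C_2$,
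\begin{equation}\label{bilinear}
\Big\|\sum_{(\theta,\theta')}Tf_\theta\,\overline{Tf_{\theta'}}\Big\|_q^q\lesssim K^{-s}D+(NK)^C.
\end{equation}
Furthermore, for every $\varepsilon>0$,
\begin{equation}\label{top}
\|Tf\|_p^p\lesssim_\varepsilon K^\varepsilon D^\mu\Big\|\sum_\theta e_\theta\Big\|_q^{q(1-\mu)}+K^{-1}D+(NK)^C.
\end{equation}
\end{lemma}

\begin{proof}
Assume $\lambda^\gamma\ge K^{100n}$, since otherwise the trivial bound suffices. By \eqref{rescale} and Minkowski's inequality,
\begin{equation}\label{esum}
\sum_\theta\|e_\theta\|_q^q\lesssim K^{-ms}D.
\end{equation}
Up to a constant, $e_\theta(z)^{1/2}$ is the $H^{-n}$ norm of a mass-preserving dilate of $e^{i\lambda\phi(z/\lambda;\cdot)}f_\theta$. Hence $|Tf_\theta|^2\lesssim e_\theta$. Also, multiplying $f_\theta$ by $b$ multiplies $e_\theta(z)^{1/2}$ by $O(\max_{|\alpha|\le n}K^{-|\alpha|}\|\partial^\alpha b\|_{L^\infty(2\theta)})$. This will be called the multiplier bound.

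\emph{Freezing the coefficients.} Form $\Br$ with $\tau=[0,1]^d$, $\delta=1/K$ and $w(\theta)=e_\theta(z)$. Cover a slab by disjoint cubes $Q$ of side $K^2$. Choose $z_Q\in Q$ such that $\beta_Q:=\Br(z_Q)$ satisfies $|Q|\beta_Q^q\le\int_Q\Br^q$. By Lemma~\ref{broad}, $\sum_Q|Q|\beta_Q^q\lesssim(NK)^C$.

Let $\Theta_Q$ be the set of $\theta$ with $e_\theta(z_Q)>\beta_Q$. Their velocities $v_\theta=v_\theta(z_Q)$ lie within $O(1/K)$ of a translate of an $m$-dimensional subspace $V$, so $\#\Theta_Q\lesssim K^m$. For the other $\theta$, the multiplier bound gives $e_\theta\lesssim K^C\beta_Q$ on $Q$.

Define $T^Q$ and $e_\theta^Q$ by replacing the phase by its first order Taylor polynomial in $z$ at $z_Q$. The $\omega$-derivatives of the remainder are $O(\lambda^{-\gamma}|z-z_Q|^{1+\gamma})$. By the multiplier bound,
\[
|Tf_\theta-T^Qf_\theta|\le K^{-10n}e_\theta^{1/2}\ \text{ on }Q,\qquad e_\theta^Q\lesssim\jb{(z-z_Q)/K^2}^Ce_\theta\ \text{ on }\R^n.
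\]
Thus on $Q$ one may discard the terms involving some $\theta\notin\Theta_Q$ and replace $T$ by $T^Q$. The resulting error in the sum in \eqref{bilinear}, and the square of the error in $Tf$, are $O(K^{-5n}\sum e_\theta+K^C\beta_Q)$. By \eqref{esum} this contributes $O(K^{-1}D+(NK)^C)$.

Let $u_\theta:=\psi_QT^Qf_\theta$, where $\psi_Q$ is a bump with $\psi_Q\ge1$ on $Q$ and spectrum in $B(0,K^{-2})$. Let $\tilde e_\theta:=\jb{(z-z_Q)/K^2}^{-M}e_\theta^Q$ with $M$ large. Then $\tilde e_\theta$ is tempered, by the multiplier bound. Moreover $|u_\theta|^2\lesssim\tilde e_\theta\lesssim\jb{(z-z_Q)/K^2}^{-10n}e_\theta$, so integrals of these functions can be summed over $Q$.

\emph{Proof of \eqref{bilinear}.} Let $\Xi$ be the surface at $z_Q$. The spectrum of $u_\theta\bar u_{\theta'}$ lies in a box centred at $\Xi(\omega_\theta)-\Xi(\omega_{\theta'})$, of thickness $O(C_2K^{-2})$ in the direction $(v_\theta,1)$ and with other sides $O(1/K)$. If $(\zeta',\zeta_n)$ is in the double of this box, then
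\[
|\zeta'\cdot v_\theta+\zeta_n|\lesssim_{C_2}K^{-2},\qquad\zeta'=-(v_\theta-v_{\theta'})+O\big((1+c_0C_2)/K\big).
\]
The vector $v_\theta-v_{\theta'}$ has length $\sim C_2/K$ and lies within $O(1/K)$ of $V$. If $m=0$ there are thus no such pairs. Otherwise the projection of $\zeta'$ to $V$ has length at least $1/K$. The first relation then confines $v_\theta$ to the $O(1/K)$-neighbourhood of an $(m-1)$-plane determined by $\zeta$. So the doubled boxes have overlap $O(K^{m-1})$. Interpolation between $L^1$ and $L^2$, using smooth projections to the boxes, gives
\[
\int\Big|\sum u_\theta\bar u_{\theta'}\Big|^q\lesssim K^{(m-1)s}\sum_\theta\int\tilde e_\theta^{\,q}.
\]
Sum over $Q$ and use \eqref{esum}.

\emph{Proof of \eqref{top}.} For $\theta\in\Theta_Q$ put $G_\theta:=\tilde e_\theta^{\,1-s/s_1}$, and let $G:=\sum G_\theta$ and $u:=\sum u_\theta$. Then $|u_\theta|^{p_1}G_\theta^{-s_1}\lesssim\tilde e_\theta^{\,q}$ and $G\lesssim K^{ms/s_1}(\sum\tilde e_\theta)^{1-s/s_1}$. By H\"older's inequality and Lemma~\ref{decoupling},
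\begin{align*}
\int|u|^p&\le\Big(\int|u|^{p_1}G^{-s_1}\Big)^\mu\Big(\int G^{s_1q/(s_1-s)}\Big)^{1-\mu}\\
&\lesssim_\varepsilon K^\varepsilon\Big(K^{ms}\sum_\theta\int\tilde e_\theta^{\,q}\Big)^\mu\Big(\int\Big(\sum_\theta\tilde e_\theta\Big)^q\Big)^{1-\mu}.
\end{align*}
Sum over $Q$, using H\"older's inequality and \eqref{esum}.
\end{proof}

\subsection{Closing the argument}

\begin{proof}[Proof (of Theorem~\ref{main})]
Let $\|f\|_p=1$. By the trivial bound one may assume $\lambda\ge K^4$. It is claimed that, for some $C_0=C_0(n,\gamma)$,
\begin{equation}\label{square}
\Big\|\sum_\theta|Tf_\theta|^2\Big\|_q^q\lesssim N^{C_0}\big(K^{-s}D+(NK)^C\big).
\end{equation}

Call two dyadic cubes of side $\rho$ \emph{close} if their centres are within $C_2\rho$. Write $\vartheta\sim\vartheta'$ if they lie in the same $\theta$ and are not close, but their parents are. Let $\rho_0\in[\lambda^{-1/2},2\lambda^{-1/2}]$ be dyadic. For dyadic $\rho_0\le\rho<1/K$ and $\tau$ of side $r=K\rho/4$, set
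\[
B_\tau:=\sum_{\substack{\vartheta\sim\vartheta'\text{ of side }\rho\\\vartheta\subseteq\tau}}Tf_\vartheta\,\overline{Tf_{\vartheta'}} .
\]
The Whitney decomposition gives
\[
\sum_\theta|Tf_\theta|^2\lesssim\sum_\rho\sum_{\tau:\,K\rho/4}|B_\tau|+\sum_{\vartheta:\,\rho_0}|Tf_\vartheta|^2 .
\]
Fix one of the $O(N)$ values of $\rho$, and apply Lemma~\ref{pruning} with $w(\tau)=|B_\tau(z)|$. Rescaling a cube of side $4r$ containing $3\tau$ and using \eqref{bilinear} gives
\[
\|B_\tau\|_q^q\lesssim r^{ms}\big(K^{-s}D+(NK)^C\big)\|f_{3\tau}\|_p^p .
\]
Every dyadic cube $\tau'$ of side at least $r$ satisfies $w(\tau')\lesssim\sum_{\vartheta\subseteq3\tau'}|Tf_\vartheta|^2$. By Lemma~\ref{broad} ii), the broad terms therefore contribute $O(N^C)$. The diagonal sum is treated in the same way, with $r=\rho_0$ and $w(\vartheta)=|Tf_\vartheta|^2$. Here $\|Tf_\vartheta\|_p^p\lesssim\rho_0^{ms}\|f_\vartheta\|_p^p$, by rescaling and the trivial bound for $\lambda\sim1$. This proves \eqref{square}.

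Since \eqref{square} holds for every modulation of $f$, Minkowski's inequality gives the same bound for $\|\sum e_\theta\|_q^q$. Insert this in \eqref{top} with $\varepsilon=s(1-\mu)/2$, and take the supremum over $f$, $\lambda$ and the phase. One obtains
\[
D\lesssim\big(N^{C_0}K^{-s/2}\big)^{1-\mu}D+K^{-1}D+(NK)^C(D^\mu+1).
\]
Choose $K\sim N^{2(C_0+1)/s}$. For large $\lambda_0$ the first two terms are absorbed on the left, as $D$ is finite. Since $\mu<1$, it follows that $D\lesssim N^C$.
\end{proof}

\end{document}
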